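# Gradings on affine and finite Hecke algebras of all types

Claude

*Autonomous unpublished manuscript*

**Abstract.** Denomme showed that blocks of degenerate affine Hecke algebras of simply connected type carry quiver Hecke gradings. He noted an obstruction in the non-degenerate case. We determine this obstruction exactly: for any root datum and any parameters, all completed blocks of the affine Hecke algebra have such gradings if and only if the characteristic is pretty good. In characteristic zero we identify the grading with a Frobenius weight grading, and deduce positivity and a hard Lefschetz theorem for simple modules. The same method gives a positive grading on the finite Hecke algebra of every complex reflection group.

## 1. Introduction

### Setting

Let $k$ be an algebraically closed field of characteristic $p\ge0$. Let $(X,\Phi,Y,\Phi^\vee)$ be a reduced based root datum with Weyl group $W$. Put $X_k=X\otimes k$, $Y_k=Y\otimes k$ and $S=\operatorname{Sym}X_k$. All parameters are $W$-invariant functions of $\alpha\in\Phi$.

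* **Affine case.** Let $\mathcal A=k[X]$, with basis $\theta_x$. Choose $a_\alpha,b_\alpha\in k^\times$, with $b_\alpha=1$ unless $\alpha^\vee\in2Y$. Put
$$G_\alpha=\frac{(a_\alpha\theta_\alpha-1)(b_\alpha\theta_\alpha+1)}{\theta_\alpha^2-1}.$$
* **Degenerate case.** Assume that no root vanishes in $X_k$. Let $\mathcal A=S$, choose $c_\alpha\in k$, and put $G_\alpha=(\alpha+c_\alpha)/\alpha$.

The Hecke algebra $H$ is the subalgebra of $\operatorname{Frac}(\mathcal A)\rtimes W$ generated by $\mathcal A$ and the elements $T_\alpha=(1+s_\alpha)G_\alpha-1$, for $\alpha$ simple. The $T_\alpha$ satisfy the braid relations, and $H=\bigoplus_wT_w\mathcal A$. This is the Bernstein–Lusztig description [Lu, §§3–5]. Its identities are universal in the parameters, so they hold over $k$.

Let $\Lambda$ be a $W$-orbit of $k$-points of $\operatorname{Spec}\mathcal A$, with maximal ideal $\mathfrak m\subset\mathcal A^W$. Write $\hat H=\hat H_\Lambda$ and $\hat{\mathcal A}=\prod_{\lambda\in\Lambda}\hat{\mathcal A}_\lambda$ for the $\mathfrak m$-adic completions, and $e_\lambda$ for the unit of $\hat{\mathcal A}_\lambda$.

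A *standard grading* on $\hat H$ is an isomorphism with the completion $\prod_dR_d$ of a graded algebra $R$ such that:

* $R$ is bounded below and has finite-dimensional pieces;
* $\hat{\mathcal A}$ is the completion of a graded subalgebra that is a product of polynomial rings generated in degree 2.

Call $p$ *pretty good* if every linearly independent set of roots stays independent in $X_k$, and likewise for coroots in $Y_k$. This is Herpel's condition [He]. It holds for $p=0$, and for every $p$ in type $GL_n$. For semisimple data it means that $p$ is very good.

### Previous results

Brundan–Kleshchev [BK] and Rouquier [Rou] constructed gradings for $GL_n$ over any field. Types B and D are treated in [VV, SVV, PW].

Denomme [De] gave quiver Hecke presentations for simply connected semisimple data. In the degenerate case he obtained gradings, with symmetric graded characters of simple modules. His final remark notes an "algebraic obstruction" to grading the affine algebras.

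Over $\mathbb C$ the logarithm removes this obstruction; see Lusztig [Lu] and Liu [Li]. Over general fields, Kong and Li [KL] recently gave presentations for all Weyl groups with equal parameters, but these are ungraded.

When there is a Springer-type model, central quotients of complex affine Hecke algebras are Ext-algebras of perverse sheaves [CG, Ka, An]; see also [Sa]. Positivity and Lefschetz properties of the Ext-grading then follow from the decomposition and relative hard Lefschetz theorems.

For finite Hecke algebras, gradings are known in the infinite series $G(d,e,n)$ [BK, Ros]. I know of no general result for the exceptional groups.

### Results

In §2 we define an explicit graded algebra $R_\Lambda$. In the degenerate case its generators have Denomme's degrees.

**Theorem A.** *Fix any root datum and any parameters.*

1. *If $p$ is pretty good, or if we are in the degenerate case, then for every $\Lambda$ there is a standard grading $\hat H_\Lambda\cong\hat R_\Lambda$. Every simple $\hat H_\Lambda$-module is graded, uniquely up to shift.*
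2. *In the affine case, if $p$ is not pretty good, then $\hat H_{\{1\}}$ has no standard grading.*

Write $L\langle i\rangle_d=L_{d-i}$. Call a grading *positive* if it is non-negative and its degree zero part is semisimple.

**Theorem B.** *Let $p=0$. Take any root datum, any parameters and any $\Lambda$, in either case.*

1. *Every simple $\hat H$-module $L$ has a unique grading such that*
$$x^i:e_\lambda L_{-i}\longrightarrow e_\lambda L_i$$
*is bijective for all $i\ge0$, all $\lambda\in\Lambda$ and all strictly dominant $x\in X$.*
2. *With these gradings, a non-split graded extension $0\to L'\langle i\rangle\to E\to L\to0$ has $i\ge1$. Hence $R_\Lambda$ is graded Morita equivalent to a positively graded algebra.*

Part 1 computes graded characters from ungraded modules. If $\theta_x$ (or $x$, in the degenerate case) has Jordan blocks of sizes $n_j$ on $e_\lambda L$, then
$$\dim_v e_\lambda L=\sum_j\big(v^{1-n_j}+v^{3-n_j}+\dots+v^{n_j-1}\big).$$

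Now let $W\subset GL(V)$ be any finite complex reflection group. Its braid group $B=\pi_1(V^{\rm reg}/W)$ is generated by the braid reflections $\sigma_D$ around reflecting hyperplanes $D$ [BMR]. Let $e_D$ be the order of the pointwise stabiliser of $D$. For $W$-invariant parameters $u_{D,1},\dots,u_{D,e_D}\in k^\times$, the Hecke algebra is
$$A_u=kB\Big/\Big(\prod_j(\sigma_D-u_{D,j})\Big).$$

**Theorem C.** *There is a number $p_0(W)$ such that the following hold for all $u$, whenever $p=0$ or $p>p_0(W)$.*

1. *$A_u$ has a positive grading.*
2. *If for each $D$ the $u_{D,j}$ are pairwise distinct, then $A_u\cong\bigoplus_nJ^n/J^{n+1}$, where $J$ is the radical.*

For example, the complex Iwahori–Hecke algebra of any finite Coxeter group, with all $q_s\neq-1$, is isomorphic to the associated graded algebra of its radical filtration.

**What is new.** Theorem A(1) is new in positive characteristic for general affine Hecke algebras, and A(2) is new. I do not claim A(1) for $p=0$. Theorem B strengthens Denomme's symmetry statement in characteristic zero. Its new content is that it holds for the explicit grading, for all root data and parameters, without a Springer-type model. Theorem C extends the existence of gradings from the infinite series to all reflection groups.

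Theorem A(2) excludes only standard gradings. The gradings and the bound in Theorem C are not explicit.

## 2. Proof of Theorem A

### 2.1. An equivariant logarithm

Let $\mathcal O$ be the completion of $k[X]$ at $1$, with maximal ideal $\mathfrak n$. Identify $\mathfrak n/\mathfrak n^2$ with $X_k$ by $\theta_x-1\mapsto x$. A *logarithm* is a $W$-equivariant linear section $\operatorname{Log}:X_k\to\mathfrak n$. It extends to an equivariant isomorphism $\hat S\cong\mathcal O$.

In very good characteristic, such maps are familiar from the quasi-logarithms of Bardsley and Richardson [BR]. We need the exact criterion.

**Lemma 1.** *A logarithm exists if and only if $p$ is pretty good.*

*Proof.* If $p=0$, take $\operatorname{Log}(x)=\log\theta_x$. We always make this choice in characteristic zero. Now let $p>0$.

Suppose a logarithm exists, and let $w\in W$. The quotient of $\hat S$ by all elements $f-wf$ is a power series ring. The corresponding quotient of $\mathcal O$ is the completion at $1$ of $k[X/(1-w)X]$. So this completion is reduced, and $X/(1-w)X$ has no $p$-torsion. Thus $1-w$ has the same rank on $X_k$ as on $X\otimes\mathbb Q$.

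Take $w=s_{\beta_1}\cdots s_{\beta_n}$, where the roots $\beta_i$ are independent. The rational rank of $1-w$ is $n$ [Ca, Lemmas 2 and 3]. On $X_k$, the image of $1-w$ lies in the span of the $\beta_i$. Its kernel contains the common kernel of the $\beta_i^\vee$. So both families are independent modulo $p$.

Conversely, let $p$ be pretty good. Then $p$ divides no coefficient of a highest root. Otherwise, replacing the corresponding simple root by the highest root would give an independent set that becomes dependent modulo $p$. So $p$ is good.

It follows that $W$ has a parabolic subgroup $W'$ of index prime to $p$ whose components all have type A. Choose it in each component of $\Phi$ as follows:

* the whole component in type A;
* $A_{n-1}$ in $B_n,C_n,D_n$;
* $A_4$ in $E_6$, and $A_6$ in $E_7,E_8$;
* the trivial group in $F_4,G_2$.

Number the simple roots of the $j$-th component of $W'$ consecutively as $\alpha_{j1},\alpha_{j2},\dots$. The simple coroots of $W'$ are independent modulo $p$. So there is $\varepsilon_{j1}\in X\otimes\mathbb Z_{(p)}$ pairing to $1$ with $\alpha_{j1}^\vee$ and to $0$ with the others. Put $\varepsilon_{j,i+1}=\varepsilon_{ji}-\alpha_{ji}$. Define $\varepsilon_{ji}^\vee\in Y\otimes\mathbb Z_{(p)}$ dually. The product of symmetric groups $W'$ permutes both families in the natural way.

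For $x\in X$, the element
$$x^0=x-\sum_{j,i}\langle x,\varepsilon^\vee_{ji}\rangle\varepsilon_{ji}$$
pairs to zero with every $\alpha_{ji}^\vee$. Hence it is $W'$-invariant, and $(wx)^0=x^0$ for $w\in W'$. Write $x^0=\sum_t n_t(x)\omega_t$ in a basis $\omega_t$ of $(X\otimes\mathbb Z_{(p)})^{W'}$.

Elements of $1+\mathfrak n$ have unique roots in $1+\mathfrak n$ of any order prime to $p$. So $\theta_y\in\mathcal O$ is defined for $y\in X\otimes\mathbb Z_{(p)}$. The map
$$x\mapsto\sum_{j,i}\langle x,\varepsilon^\vee_{ji}\rangle(\theta_{\varepsilon_{ji}}-1)+\sum_tn_t(x)(\theta_{\omega_t}-1)$$
is a $W'$-equivariant section. Average it over $W/W'$. ∎

### 2.2. The graded algebra

Assume the hypothesis of Theorem A(1). As in [Li], we record the orders of vanishing of the $G_\alpha$. Let $[\,\cdot\,]$ be $1$ for a true statement and $0$ for a false one. In the affine case put
$$m_\alpha(\lambda)=[a_\alpha\alpha(\lambda)=1]+[b_\alpha\alpha(\lambda)=-1]-[\alpha(\lambda)=1]-[\alpha(\lambda)=-1].\tag{1}$$
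In the degenerate case put $m_\alpha(\lambda)=[\alpha(\lambda)=-c_\alpha]-[\alpha(\lambda)=0]$.

We have $m_{w\alpha}(w\lambda)=m_\alpha(\lambda)\ge-1$. For the inequality, note that if $p=2$ is pretty good, then all $b_\alpha=1$.

Moreover, $m_\alpha(\lambda)=-1$ implies $s_\alpha\lambda=\lambda$. Indeed, in the affine case either $\alpha(\lambda)=1$, or $\alpha(\lambda)=-1$ and $\alpha^\vee\in2Y$. In the degenerate case $\alpha(\lambda)=0$.

Let $P=\bigoplus_{\lambda\in\Lambda}Se_\lambda$, with the diagonal $W$-action. In $P[\Phi^{-1}]\rtimes W$ put
$$g_\alpha=\sum_\lambda\alpha^{m_\alpha(\lambda)}e_\lambda,\qquad h_\alpha=\sum_{m_\alpha(\lambda)=-1}\alpha^{-1}e_\lambda,\qquad \tau_\alpha=s_\alpha g_\alpha+h_\alpha.$$
Define $R=R_\Lambda$ to be the subalgebra generated by $P$ and the $\tau_\alpha$ for $\alpha$ simple. For a given root datum, it depends only on the $W$-set $\Lambda$ and the function $m$.

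Put $d(\lambda)=\sum_{\beta>0}m_\beta(\lambda)$. Grade the ambient algebra by $\deg X_k=2$ and $\deg(we_\lambda)=d(w\lambda)-d(\lambda)$. For simple $\alpha$ we have $d(s_\alpha\lambda)-d(\lambda)=m_{-\alpha}(\lambda)-m_\alpha(\lambda)$. So $R$ is a graded subalgebra, with
$$\deg\tau_\alpha e_\lambda=m_\alpha(\lambda)+m_{-\alpha}(\lambda).$$

Let $\Delta=\prod_{\beta>0}g_\beta$. Since $s_\alpha(\Delta)=\Delta g_{-\alpha}/g_\alpha$, the anti-involution $fw\mapsto\Delta^{-1}w^{-1}f\Delta$ fixes $P$ pointwise and fixes each $\tau_\alpha$. It sends $\tau_\alpha e_\lambda$ to $\tau_\alpha e_{s_\alpha\lambda}$, so it preserves degrees on $R$. We obtain a duality on finite-dimensional graded modules, with
$$e_\lambda(E^*)_d=(e_\lambda E_{-d})^*.\tag{2}$$

### 2.3. Proof of A(1)

In the affine case, identify $\hat{\mathcal A}_\lambda$ with $\mathcal O$ by $\theta_x\mapsto\lambda(x)\theta_x$, and then with $\hat S$ by Lemma 1. In the degenerate case use translation by $\lambda$. This gives a $W$-equivariant identification $\hat{\mathcal A}=\hat P$. Let $Q$ be its total ring of fractions. The $T_w$ are triangular with respect to the basis $W$, so
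$$\hat H=\bigoplus_wT_w\hat P\subset Q\rtimes W.$$

We claim that
$$G_\alpha=g_\alpha v_\alpha\quad\text{with }v_\alpha\in\hat P^\times.\tag{3}$$
This is clear in the degenerate case. In the affine case, consider the ideal generated by all $f-s_\alpha f$. Write $\langle X,\alpha^\vee\rangle=n\mathbb Z$. Then $n\neq0$ in $k$, because $p$ is pretty good. In $\hat S$ the ideal is therefore $(\alpha)$. In $\mathcal O$ it is $(\theta_\alpha^n-1)=(\theta_\alpha-1)$. Hence $(\theta_\alpha-\alpha(\lambda))e_\lambda$ is a unit multiple of $\alpha e_\lambda$, and (3) follows from (1).

By (3),
$$T_\alpha+1=\tau_\alpha v_\alpha+(g_\alpha-h_\alpha)v_\alpha,\qquad g_\alpha-h_\alpha\in P.$$
Thus $\tau_\alpha\in T_\alpha\hat P^\times+\hat P$, and $R\subset\hat H$.

Choose a reduced expression for each $w$, and let $\tau_w$ be the corresponding product. Then $\tau_w\in T_w\hat P^\times+\sum_{y<w}T_y\hat P$. So $\hat H=\bigoplus_w\tau_w\hat P$.

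The $\tau_w$ are also a right $P[\Phi^{-1}]$-basis of $P[\Phi^{-1}]\rtimes W$, again by triangularity. Since $P[\Phi^{-1}]\cap\hat P=P$, we conclude that
$$R=\bigoplus_w\tau_wP,\qquad \hat R=\hat H.\tag{4}$$

The simple $\hat H$-modules are the simple modules of the finite-dimensional graded algebra $R/S^W_{>0}R$. Simple modules of such an algebra are gradable, uniquely up to shift. ∎

**Remark.** Equation (4) gives a presentation of $R$ over $P$ with no quotient by torsion. The relations are
$$\tau_\alpha f-s_\alpha(f)\tau_\alpha=h_\alpha(f-s_\alpha f),\qquad \tau_\alpha^2=\sum_{m_\alpha(\lambda)\ge0}g_\alpha g_{-\alpha}e_\lambda,$$
together with the expansion of each braid difference in the basis (4). These expansions involve only shorter words, because the leading coefficients agree. So the relations reduce every word to the basis (4).

### 2.4. Proof of A(2)

Take $\Lambda=\{1\}$, so that $\hat{\mathcal A}=\mathcal O$. The group $W$ acts faithfully on the domain $\mathcal O$. Hence the centre of $\hat H$ is $\mathcal O^W$.

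A standard grading gives an action of $k^\times$ on $\hat H$ that preserves $\mathcal O$ and the centre. This action normalises
$$\operatorname{Gal}(\operatorname{Frac}\mathcal O/\operatorname{Frac}\mathcal O^W)=W.$$
Since $k^\times$ is divisible and $\operatorname{Aut}W$ is finite, it commutes with $W$.

So $W$ preserves the degree 2 part of $\mathcal O$, which maps isomorphically onto $\mathfrak n/\mathfrak n^2$. This gives a logarithm. By Lemma 1, $p$ is pretty good. ∎

## 3. Frobenius automorphisms

This section restates theorems of Grothendieck, Deligne and Lafforgue in the form we need. Using them to put weights on completed fundamental groups follows Pridham [Pr].

Fix a prime $\ell$ and identify $k=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $U$ be a smooth connected variety over $\overline{\mathbb Q}$, and let $\Gamma=\pi_1(U(\mathbb C))$.

Let $t_1,\dots,t_n$ be local coordinates at a point of a smooth variety $Z$. Let $Z\setminus\{t_1\cdots t_n=0\}\to U$ be a morphism, with all data defined over $\overline{\mathbb Q}$. A small torus around the point gives a homomorphism $\nu:\mathbb Z^n\to\Gamma$, up to conjugacy. We call $\nu$ a *cusp*. If $n=1$, we call $\nu(\pm1)$ *boundary loops*.

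Fix finitely many cusps, and finitely many morphisms $C\to U$ from smooth connected curves over $\overline{\mathbb Q}$. For a prime $r$, let $\Pi$ be the prime-to-$r$ profinite completion of $\Gamma$.

Representations of $\Pi$ are finite-dimensional, continuous, and defined over finite extensions of $\mathbb Q_\ell$. Given an automorphism $\varphi$ of $\Pi$, a *$\varphi$-module* is a representation with an invertible operator $F$ satisfying $Fg=\varphi(g)F$.

**Proposition 2.** *For every sufficiently large $r$, there are a power $N>1$ of $r$, a continuous automorphism $\varphi$ of $\Pi$, and a $\varphi$-module structure $F_L$ on each irreducible $L$ with $L\circ\varphi\cong L$, satisfying the following.*

**(F1)** *For each chosen cusp, $\varphi\circ\nu$ is conjugate in $\Pi$ to $\nu^N$.*

**(F2)** *Let $z\in k^\times$, and let*
$$0\to(L',zF_{L'})\to E\to(L,F_L)\to0$$
*be an exact sequence of $\varphi$-modules that does not split over $\Pi$. Then $|z|=N^{i/2}$ for an integer $i\ge1$. Suppose also that, for a chosen curve $C$, the image of $\pi_1(C)$ has finite index in $\Gamma$, and the loops around all punctures of $C$ have finite order on $E$. Then $i=1$.*

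**(F3)** *For each chosen boundary loop $\gamma$, there is $g\in\Pi$ with $g\varphi(\gamma)g^{-1}=\gamma^N$ such that, for every $L$ as above, the eigenvalues of $gF_L$ on $\operatorname{Gr}^M_iL$ have absolute value $N^{-i/2}$. Here $M$ is the monodromy filtration of the logarithm of the unipotent part of $\gamma$.*

*The same holds for $(\varphi^n,N^n)$ with $n\ge1$, and after composing $\varphi$ with an inner automorphism.*

Recall that the monodromy filtration of a nilpotent operator $x$ is characterised by $xM_i\subset M_{i-2}$ and $x^i:\operatorname{Gr}^M_i\xrightarrow{\sim}\operatorname{Gr}^M_{-i}$.

*Proof.* Choose a number field $K$ over which all the data are defined. Include a base point, the punctures, and normal crossing compactifications. For large $r$, everything has good reduction at a prime above $r$. Let $\mathbb F_N$ be its residue field and $U_0$ the reduction of $U$. Let $\varphi$ be the action on $\Pi$ of an arithmetic Frobenius element of $\operatorname{Gal}(\overline{\mathbb Q}/K)$ at this prime.

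The Galois group acts on the local fundamental group $\hat{\mathbb Z}(1)^n$ of a cusp by the cyclotomic character. This gives (F1).

The specialisation theorem [SGA1, XIII] identifies $\Pi$ with the prime-to-$r$ geometric fundamental group of $U_0$. It is compatible with Frobenius, with the curves, and with their inertia groups. So $\varphi$-modules are lisse Weil sheaves on $U_0$, with $F^{-1}$ acting as a geometric Frobenius element.

Scale $F_L$ so that this sheaf has determinant of finite order [D1, 1.3.4]. An irreducible lisse sheaf with this property is pure of weight 0 ([La, VII.7], [D2, Théorème 1.6]).

In (F2), the extension class is nonzero and Frobenius-invariant. So $z$ is an eigenvalue of geometric Frobenius on $H^1(U_0\otimes\overline{\mathbb F}_N,\mathcal F)$, where $\mathcal F=\mathcal Hom(L,L')$ is pure of weight 0. This cohomology group has integer weights $\ge1$ [D1, 3.3.5].

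Under the extra hypothesis, the class stays nonzero on $C$ because the index is finite. It vanishes on each inertia group by Maschke's theorem. So it lies in the geometric cohomology $H^1(\bar C,j_*\mathcal F)$, where $j:C\to\bar C$ is the smooth compactification. This group is pure of weight 1 [D1, 3.2.3].

For (F3), choose $g$ so that $\operatorname{Ad}(g)\varphi$ comes from an arithmetic Frobenius in the decomposition group of the puncture. For a sheaf of weight 0 on a curve, $\operatorname{Gr}_i^M$ is pure of weight $i$ [D1, 1.8.4].

Taking powers of $\varphi$ amounts to extending $\mathbb F_N$. Replacing $\varphi$ by $\operatorname{Ad}(g)\varphi$ replaces each $F$ by $gF$. ∎

We also need an elementary observation. Let $\mathfrak o$ be the ring of integers of a finite extension of $\mathbb Q_\ell$. The unit group of a module-finite $\mathfrak o$-algebra is profinite and has an open pro-$\ell$ subgroup. So any homomorphism from $\Gamma$ to that unit group extends continuously to $\Pi$ when $r$ is large.

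## 4. Proof of Theorem C

We use the freeness theorem: the generic Hecke algebra is free of rank $|W|$ over $\mathbb Z[u_{D,j}^{\pm1}]$. This is classical for Coxeter groups. In general it was conjectured in [BMR] and proved by many authors; see [Et] for the history and [Ts] for the last cases.

Until Step 4, let $k=\mathbb C$. Choose $\ell$ and $\mathbb C\cong\overline{\mathbb Q}_\ell$ so that all $u_{D,j}$ are $\ell$-adic units. This is possible by Cassels' theorem [Cs]: a finitely generated field of characteristic zero embeds in some $\mathbb Q_\ell$ with finitely many prescribed nonzero elements becoming units.

Take $U=V^{\rm reg}/W$, so that $\Gamma=B$. Choose the $\sigma_D$ as boundary loops. Let $C$ be the intersection of $V^{\rm reg}$ with a general affine line over $\overline{\mathbb Q}$. By Zariski's theorem, $\pi_1(C)$ surjects onto $\pi_1(V^{\rm reg})$, which has finite index in $B$. For large $r$, the natural map extends to $\rho:\Pi\to A_u^\times$.

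### Step 1. Reduction to roots of unity

By (F1), $\rho\varphi(\sigma_D)$ is conjugate to $\rho(\sigma_D)^N$. The polynomial $\prod_j(t-u_{D,j})$ divides $\prod_j(t^N-u_{D,j}^N)$. So $\rho\varphi$ defines a homomorphism
$$A_{u^N}\longrightarrow A_u.\tag{5}$$
It is surjective because $\varphi(B)$ is dense in $\Pi$. Both sides have dimension $|W|$, so it is an isomorphism. The same holds for every power of $N$.

Let $I$ be the constructible set of parameters $u'$ with $A_{u'}\cong A_u$. In case 2, also require the $u'_{D,j}$ to be distinct for each $D$. Take $r$ larger than the order of every root of unity among the ratios $u_{D,i}/u_{D,j}$. Then $I$ contains all $u^{N^n}$.

Let $G$ be the Zariski closure of the group generated by $u$ in the parameter torus. By the Skolem–Mahler–Lech theorem, a regular function that vanishes at $u^n$ for infinitely many $n$ does so along an arithmetic progression. It therefore vanishes on a component of $G$.

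Hence $I\cap G$ is dense in some component of $G$, and so contains a nonempty open subset of $G$. Torsion points are dense in $G$. We may therefore assume that all $u_{D,j}$ are roots of unity.

### Step 2. The grading

Repeat the construction for these parameters, with $r$ prime to their orders, and put $A=A_u$. After replacing $\varphi$ by a power, we have $u^N=u$. Then (5) is an automorphism of $A$, which we also call $\varphi$. After taking a further power, it fixes the isomorphism class of every simple module.

Choose $a\in A^\times$ mapping to $(F_L)_L$ in $A/J=\prod_L\operatorname{End}L$. Then $\varphi'=\operatorname{Ad}(a^{-1})\varphi$ is the identity on $A/J$. In particular, $\varphi'$ is $A$-linear on $J/J^2$.

The left module $A/J^2$ is a $\varphi$-module with $F(y)=a\varphi'(y)$. Its quotient $A/J$ is a direct sum of $\varphi$-modules $(L,F_L)$.

Let $z$ be an eigenvalue of $\varphi'$ on $J/J^2$. Choose a simple quotient $L'$ of the cokernel of $\varphi'-z$ on $J/J^2$. Pushing out gives
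$$0\to(L',zF_{L'})\to E'\to A/J\to0.$$
Here $JE'=L'$, so $E'$ is not semisimple. Thus the preimage $E$ of some summand $(L,F_L)$ is a non-split extension. By (F2), $|z|=N^{i/2}$ with $i\ge1$ an integer.

Since $J^n/J^{n+1}$ is a quotient of $(J/J^2)^{\otimes n}$, the eigenvalues of $\varphi'$ on it have absolute values $N^{d/2}$ with integers $d\ge n$.

Let $A_d$ be the sum of the generalised eigenspaces of $\varphi'$ for eigenvalues of absolute value $N^{d/2}$. Then $A=\bigoplus_{d\ge0}A_d$ is an algebra grading, with $A_0\cong A/J$. This proves part 1 over $\mathbb C$.

### Step 3. Distinct parameters

Now suppose the parameters are distinct. Then each $\sigma_D$ has finite order in $A$, since it satisfies a polynomial whose roots are distinct roots of unity.

The loops around the finite punctures of $C$ are conjugate to powers of the $\sigma_D$. The loop at infinity is, up to orientation, the central full twist $\pi$, given by $t\mapsto e^{2\pi it}v$. We show that $\pi$ has finite order on the extension $E$ of Step 2.

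As $E$ is non-split, $\pi$ acts on $L$ and $L'$ by the same scalar $\omega$. The $\sigma_D$ generate $B$, so $\det_L\pi$ is a root of unity. Hence so is $\omega$.

Suppose that $\epsilon=\omega^{-1}\pi-1$ is nonzero on $E$. It then induces an isomorphism $L\to L'$. So $E$ is free of rank $n=\dim L$ over $k[\epsilon]/(\epsilon^2)$, and $B$ acts linearly over this ring. The determinant of each $\sigma_D$ over this ring has finite order, so lies in $k^\times$. But $\det\pi=\omega^n(1+n\epsilon)\notin k^\times$, a contradiction.

Thus (F2) gives $i=1$. So $J^n/J^{n+1}$ lies entirely in degree $n$, and $A\cong\bigoplus_nJ^n/J^{n+1}$.

### Step 4. Other fields

Let $\mathcal P=\operatorname{Spec}\mathbb Z[u_{D,j}^{\pm1}]$. Fix a list of $|W|$ non-negative degrees and a list of matrix sizes. Consider bases of the Hecke algebra that are homogeneous of these degrees for an algebra grading, and whose degree zero elements are matrix units of these sizes.

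Such bases form a scheme of finite type over $\mathcal P$. Its image is constructible by Chevalley's theorem. Every point of $\mathcal P_{\mathbb Q}$ comes from a complex point, so by Step 2 these images cover $\mathcal P_{\mathbb Q}$.

By compactness of the constructible topology, finitely many of them cover $\mathcal P_{\mathbb Q}$. The complement of their union is constructible and has no point of characteristic zero. It therefore lies over finitely many primes.

For part 2, argue in the same way over the open set of distinct parameters. Add the open condition that degrees 0 and 1 generate the algebra. ∎

## 5. Proof of Theorem B

### Step 1. Reduction to roots of unity

The algebra $R$ is defined over $\mathbb Q$. It depends only on the stabiliser of one $\lambda\in\Lambda$ and on the integers $m_\alpha(\lambda)$. The assertions are invariant under extension of algebraically closed fields.

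In the degenerate case, these data are fixed by finitely many homogeneous $\mathbb Q$-linear equations and inequations in $(\lambda,c)$. They therefore occur at a rational point. The affine algebra with $a_\alpha=e^{c_\alpha}$, $b_\alpha=1$ and weight $e^\lambda$ then has the same data. So it suffices to treat the affine case.

There the data are fixed by knowing which of the equations $w\lambda=\lambda$ and those in (1) hold. In the torus of all $(\lambda,a,b)$, the equations that hold define a union of components of an algebraic subgroup. The failure of the others is an open condition. So the same data occur at a torsion point.

We may thus assume that $k=\mathbb C\cong\overline{\mathbb Q}_\ell$ and that $\lambda,a,b$ have finite order. Fix a strictly dominant $x\in X$.

### Step 2. The affine braid group

Let $\mathbb T=X\otimes\mathbb G_m$, so that $\mathbb T(\mathbb C)=X_{\mathbb C}/X$. Let $\mathbb T^{\rm reg}$ be the complement of the kernels of the coroots. We recall two standard facts.

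First, the orbifold fundamental group $B$ of $\mathbb T^{\rm reg}/W$ is the braid group of $X\rtimes W$ [vdL]. For a general root datum, this is the affine Artin group extended by the stabiliser of the fundamental alcove. The element $T_w$ is represented by a minimal gallery from that alcove to its $w$-translate. The path passes each complexified wall by a clockwise half-turn.

Second, $H$ is the quotient of $kB$ by the relations $(T_s+1)(T_s-q_s)=0$, for the affine simple reflections $s$ [Lu, §§2–3]. Each $q_s$ is some $a_\alpha b_\alpha^{\pm1}$. For dominant $y$, we have $\theta_y=\zeta(y)T_y$, where $T_y$ corresponds to translation by $y$. Here $\zeta$ is a character of $X$ whose values are monomials in square roots of the $q_s$. In our situation the $q_s$ and $\zeta$ have finite order.

Let $\mathbb T^\circ\subset\mathbb T^{\rm reg}$ be the open set where $W$ acts freely, and take $U=\mathbb T^\circ/W$. The map $\Gamma\to B$ is surjective. Its kernel is normally generated by the boundary loops around the divisors in $\mathbb T^{\rm reg}\setminus\mathbb T^\circ$. Each $T_s$ is also the image of a boundary loop.

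Choose a basis of $X$ consisting of strictly dominant elements. To obtain one, extend a primitive strictly dominant element to a basis, and add large multiples of it to the other members. This basis identifies $\mathbb T$ with $\mathbb G_m^n\subset\mathbb A^n$.

Points of $\mathbb T$ near the origin lie in the tube where the imaginary part is strictly dominant. This tube lies in $\mathbb T^\circ$. So the origin defines a cusp $\nu:X\to\Gamma$.

For dominant $y$, the straight path in the tube in direction $y$ passes every wall clockwise. Hence we may choose $\nu$ in its conjugacy class so that $\nu(y)$ maps to $\zeta(y)^{-1}\theta_y\in H$ for all $y\in X$. Finally, $\gamma=\nu(x)$ is a boundary loop: within the tube it is homotopic to a small loop of the cocharacter $x$.

We apply Proposition 2 to $\nu$ and all these boundary loops.

### Step 3. Frobenius acts on $\hat H$

Choose $\mathfrak o$ containing all the roots of unity above. The $\mathfrak o$-form of $H$ is finite over $\mathfrak o[X]^W$. Modulo $\mathfrak m^n$, each of the finitely many generators of $\mathfrak o[X]^W$ is an element of $\mathfrak o$ plus a nilpotent. So the image of the $\mathfrak o$-form in $H/\mathfrak m^nH$ is module-finite over $\mathfrak o$.

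The kernel of $(H/\mathfrak m^nH)^\times\to(H/\mathfrak mH)^\times$ is unipotent, so its compact subgroups are pro-$\ell$. Therefore one large $r$ works for all $n$, and we obtain $\rho:\Pi\to\hat H^\times$.

Take $r$ odd and prime to the orders of $\lambda$, $\zeta$ and the $q_s$. Replace $\varphi$ by a power so that $N\equiv1$ modulo these orders. Compose it with an inner automorphism so that $\varphi\circ\nu=\nu^N$.

By (F1), $\rho\varphi$ kills the kernel of $\Gamma\to B$. As in (5), it respects the quadratic relations. So it defines a homomorphism $H\to\hat H$, with
$$\theta_y\longmapsto\theta_{Ny}.\tag{6}$$
Since $\lambda^N=\lambda$, this maps $\mathfrak m$ into $\mathfrak m$. The induced endomorphism of each $H/\mathfrak m^nH$ is surjective by density, hence bijective. We obtain an automorphism $\varphi$ of $\hat H$ with $\varphi\rho=\rho\varphi$.

### Step 4. Comparison with the grading

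Let $\psi$ be the automorphism of $\hat H=\hat R$ that acts by $N^{d/2}$ in degree $d$.

**Lemma 3.** *After replacing $(\varphi,N)$ by a power, we have $\varphi=\operatorname{Ad}(f)\psi$ for some $f\in\hat P^\times$.*

*Proof.* We have $ye_\lambda=\log(\theta_y/\lambda(y))e_\lambda$. So (6) shows that $\eta=\psi^{-1}\varphi$ is the identity on $\hat P$. It extends to the central localisation $Q\rtimes W$ of $\hat H$.

The subalgebra $Q$ is its own centraliser. Hence $\eta(w)=\xi_ww$ for a cocycle $\xi:W\to Q^\times$.

For a simple reflection $s=s_\alpha$, triangularity gives $\hat H\cap(Q+Qs)=\hat P+\hat P\tau_\alpha$. The coefficients of $s$ in this set form a free $\hat P$-module of rank one. As $\eta$ maps the set onto itself, $\xi_s\in\hat P^\times$. So $\xi$ takes values in $\hat P^\times$.

The group $H^1(W,\hat P^\times)$ is killed by $|W|$, and $\hat P^\times$ is divisible. So $\xi$ is cohomologous to a cocycle $\xi'$ with $(\xi')^{|W|}=1$. Each $\xi'_we_\lambda$ is then a scalar multiple of $e_\lambda$.

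The corresponding automorphism $\eta'$ commutes with $\psi$ and has order dividing $|W|$. We have $\varphi=\psi\operatorname{Ad}(f')\eta'$ with $f'\in\hat P^\times$. Taking $|W|$-th powers proves the lemma. ∎

Let $g$ be the element given by (F3) for $\gamma=\nu(x)$. Since $\varphi(\gamma)=\gamma^N$ already, $\rho(g)$ commutes with $\theta_{Nx}$. As $x$ is regular, the centraliser of $\theta_{Nx}$ in $\hat H$ is $\hat H\cap Q=\hat P$.

Replace $\varphi$ by $\operatorname{Ad}(g)\varphi$. Then the conclusion of Lemma 3 still holds, and (F3) holds for $\gamma$ with $g=1$.

### Step 5. Hard Lefschetz

For a finite-dimensional graded module $E$, let $D_E$ act by $N^{d/2}$ on $E_d$. Then $(E,fD_E)$ is a $\varphi$-module.

Give a simple module $L$ any of its gradings. Then $L\circ\varphi\cong L$, and Schur's lemma gives
$$F_L=\kappa_LfD_L,\qquad\kappa_L\in k^\times.$$

The logarithm of the unipotent part of $\gamma$ on $L$ is the degree 2 operator $x$. So its monodromy filtration consists of graded $\hat P$-submodules.

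Let $f(\lambda)$ be the constant term of $fe_\lambda$. The other terms of $fe_\lambda$ raise degree. Hence the eigenvalues of $F_L$ on $\operatorname{Gr}_i^Me_\lambda L$ are $\kappa_Lf(\lambda)N^{d/2}$, where $d$ runs over the degrees that occur there.

For $e_\lambda L\ne0$, define $\delta=\delta(L,\lambda)$ by
$$|\kappa_Lf(\lambda)|=N^{-\delta/2}.\tag{7}$$
By (F3), $\operatorname{Gr}_i^Me_\lambda L$ is concentrated in degree $\delta-i$. So $\delta$ is an integer, and
$$x^i:e_\lambda L_{\delta-i}\xrightarrow{\ \sim\ }e_\lambda L_{\delta+i}\qquad(i\ge0).$$
In particular, $\delta$ is the centre of symmetry of the grading on $e_\lambda L$. It does not depend on $x$.

Let $\lambda,\mu$ be weights of $L$. By (7), the difference $\delta(L,\lambda)-\delta(L,\mu)$ depends only on $f(\lambda)/f(\mu)$. So it is the same for the simple module $L^*$. By (2), it changes sign under duality. It is therefore zero.

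Thus exactly one shift of $L$ makes all $\delta(L,\lambda)$ vanish. This proves part 1.

### Step 6. Positivity

Use these normalised gradings. Then (7) gives $|\kappa_L|=|f(\lambda)|^{-1}$ for every weight $\lambda$ of $L$. Hence $|\kappa_{L^*}|=|\kappa_L|$.

Let $0\to L'\langle i\rangle\to E\to L\to0$ be a non-split graded extension. It does not split as an ungraded extension, since the degree zero part of a splitting would be a splitting. So it does not split over $\Pi$.

The operator $\kappa_LfD_E$ induces $F_L$ on $L$ and $(\kappa_L/\kappa_{L'})N^{i/2}F_{L'}$ on $L'$. By (F2),
$$|\kappa_L/\kappa_{L'}|\,N^{i/2}\ge N^{1/2}.$$
The dual extension $0\to L^*\langle i\rangle\to E^*\langle i\rangle\to L'^*\to0$ gives
$$|\kappa_{L'}/\kappa_L|\,N^{i/2}\ge N^{1/2}.$$
Multiplying these inequalities yields $i\ge1$.

Finally, let $P_L$ be the graded projective cover of $L$. By induction, its $n$-th radical layer contains only modules $L'\langle i\rangle$ with $i\ge n$. The degree $i$ part of $\operatorname{Hom}_R(P_{L'},P_L)$ has dimension $[P_L:L'\langle i\rangle]$. Hence $\operatorname{End}_R(\bigoplus_LP_L)^{\rm op}$ is positively graded, and it is graded Morita equivalent to $R$. ∎

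## References

* [An] J. Antor, *Geometric realizations of affine Hecke algebras with unequal parameters*, arXiv:2505.02942.
* [BK] J. Brundan, A. Kleshchev, *Blocks of cyclotomic Hecke algebras and Khovanov–Lauda algebras*, Invent. Math. 178 (2009).
* [BMR] M. Broué, G. Malle, R. Rouquier, *Complex reflection groups, braid groups, Hecke algebras*, J. reine angew. Math. 500 (1998).
* [BR] P. Bardsley, R. W. Richardson, *Étale slices for algebraic transformation groups in characteristic p*, Proc. London Math. Soc. 51 (1985).
* [Ca] R. W. Carter, *Conjugacy classes in the Weyl group*, Compositio Math. 25 (1972).
* [CG] N. Chriss, V. Ginzburg, *Representation Theory and Complex Geometry*, Birkhäuser, 1997.
* [Cs] J. W. S. Cassels, *An embedding theorem for fields*, Bull. Austral. Math. Soc. 14 (1976).
* [D1] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
* [D2] P. Deligne, *Finitude de l'extension de Q engendrée par des traces de Frobenius, en caractéristique finie*, Mosc. Math. J. 12 (2012).
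* [De] R. Denomme, *Affine Hecke algebras and quiver Hecke algebras*, arXiv:1311.3745.
* [Et] P. Etingof, *Proof of the Broué–Malle–Rouquier conjecture in characteristic zero*, Arnold Math. J. 3 (2017).
* [He] S. Herpel, *On the smoothness of centralizers in reductive groups*, Trans. Amer. Math. Soc. 365 (2013).
* [Ka] S. Kato, *An exotic Deligne–Langlands correspondence for symplectic groups*, Duke Math. J. 148 (2009).
* [KL] F. Kong, Z.-W. Li, *The cyclotomic non-degenerate Hecke algebras of arbitrary Weyl groups*, arXiv:2608.22016.
* [La] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).
* [Li] W. Liu, *Knizhnik–Zamolodchikov functor for degenerate double affine Hecke algebras: algebraic theory*, Represent. Theory 26 (2022).
* [Lu] G. Lusztig, *Affine Hecke algebras and their graded version*, J. Amer. Math. Soc. 2 (1989).
* [Pr] J. P. Pridham, *Weight decompositions on étale fundamental groups*, arXiv:math/0510245.
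* [PW] L. Poulain d'Andecy, R. Walker, *Affine Hecke algebras and generalisations of quiver Hecke algebras for type B*, arXiv:1712.05592.
* [Ros] S. Rostam, *Cyclotomic quiver Hecke algebras and Hecke algebra of G(r,p,n)*, arXiv:1609.08908.
* [Rou] R. Rouquier, *Quiver Hecke algebras and 2-Lie algebras*, arXiv:1112.3619.
* [Sa] J. Sauter, *Generalized quiver Hecke algebras*, arXiv:1306.3892.
* [SGA1] A. Grothendieck, M. Raynaud, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.
* [SVV] P. Shan, M. Varagnolo, E. Vasserot, *Canonical bases and affine Hecke algebras of type D*, Adv. Math. 227 (2011).
* [Ts] S. Tsuchioka, *BMR freeness for icosahedral family*, Exp. Math. 29 (2020).
* [vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
* [VV] M. Varagnolo, E. Vasserot, *Canonical bases and affine Hecke algebras of type B*, Invent. Math. 183 (2011).
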